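# Subexponential debordering of formulas and branching programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polynomial has border formula size at most $s$ if it is a limit of polynomials computed by formulas of size $s$. Debordering asks for the cost of computing such a limit exactly. Good answers are known for some restricted models, such as Waring rank. For general formulas and algebraic branching programs, the known bounds are exponential in $s$, which is no better than listing the monomials.

We prove subexponential bounds for both models. A limit of formulas of size $s$ has a formula of size $2^{\tilde O(\sqrt s)}$, and a limit of branching programs with $s$ edges has a branching program of size $2^{\tilde O(s^{2/3})}$. For every fixed $p$, limits of symbolic determinants whose coefficient matrices have rank at most $p$ have polynomial-size circuits.

These results come from a method that turns equations for a model into circuits for its closure. The method also shows that the border of constant-depth circuits has circuits of size $2^{s^{o(1)}}$, and that strong algebraic natural proofs would make $\mathsf{VQP}$ closed under limits.

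## 1 Introduction

The *formula size* $\mathsf F(f)$ of a polynomial $f$ over $\mathbb C$ is the least number of leaves in an arithmetic formula computing $f$. The *border formula size* $\underline{\mathsf F}(f)$ is the least $s$ such that $f$ is a limit of polynomials of formula size at most $s$. For example,
$$\sum_{i=1}^n y_i\prod_{j\ne i}x_j=\lim_{\epsilon\to0}\frac1\epsilon\Big[\prod_{i=1}^n(x_i+\epsilon y_i)-\prod_{i=1}^n x_i\Big],$$
and the formula on the right reads each variable at most twice. This limit can be removed by interpolating in $\epsilon$. In general, the known bounds on the order of cancellation in $\epsilon$ are exponential [LL89, Bür04], and interpolation is too expensive. Branching program size $\mathsf B(f)$, counted in edges, and circuit size $\mathsf L(f)$ have border versions $\underline{\mathsf B}$ and $\underline{\mathsf L}$, defined in the same way.

Border measures are the ones accessible to algebraic geometry. Mulmuley and Sohoni [MS01] and Bürgisser [Bür04] therefore proposed to replace Valiant's conjectures by their border versions. It is not known whether the two versions are equivalent (see [Bür26]), and even the inclusion $\overline{\mathsf{VF}}\subseteq\mathsf{VNP}$ is open [DGIJL24]. An upper bound on an exact measure in terms of a border measure is called a *debordering* result. The survey [DL25] describes what is known.

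The known results concern restricted models.

- Noncommutative and read-once oblivious branching programs are closed under limits, by Nisan's characterization [Nis91].
- Limits of depth-3 circuits of bounded top fan-in have small branching programs [DDS21].
- Symbolic determinants with coefficient matrices of rank one are closed under limits [CGGR23].
- A form of degree $d$ and border Waring rank $r$ has Waring rank at most $4^r d$, by a theorem of Dutta, Gesmundo, Ikenmeyer, Jindal and Lysikov [DGIJL24]. Shpilka [Shp25] improved this to $r^{O(\sqrt r)}d$.

For general formulas there is a trivial bound. If the $i$-th variable is read $p_i$ times and $\sum_i p_i\le s$, then the limit has at most $\prod_i(p_i+1)\le 2^s$ monomials. We are not aware of any earlier bound below $2^{O(s)}$, for formulas or for branching programs.

### Main result

**Theorem 1 (Subexponential debordering).** *Let $f$ be a polynomial over $\mathbb C$.*

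1. *If $\underline{\mathsf F}(f)\le s$, then $\mathsf F(f)\le 2^{O(\sqrt s\,\log^3 s)}$.*
2. *If $\underline{\mathsf B}(f)\le s$, then $\mathsf B(f)\le 2^{O(s^{2/3}\log^4 s)}$.*

There is no restriction on depth, width, degree or number of variables. Theorem 1 is derived from a parameterized bound.

**Theorem 2.** *Let $f\in\mathbb C[x_1,\dots,x_n]$ and $p\ge2$.*

1. *If $f$ is a limit of formulas that read each variable at most $p$ times, then $\mathsf L(f)\le 2^{O(p\log^2p)}\,n^{O(\log p)}$.*
2. *If $f$ is a limit of polynomials $\det(A_0+\sum_i x_iA_i)$, with square matrices of any size and $\operatorname{rank}A_i\le p$ for $i\ge1$, then $\mathsf L(f)\le 2^{O(p^2\log^3p)}\,n^{O(\log p)}$.*

So these closures lie in $\mathsf{VP}$ for constant $p$, and in the quasi-polynomial class $\mathsf{VQP}$ for polylogarithmic $p$. To our knowledge, such a bound for determinants was known only in rank one. Nisan's argument does not apply here, since formulas that read each variable three times can require read-once oblivious branching programs of exponential width in every variable order [KNS16].

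The proof converts a lower bound method into a debordering result. The same conversion applies to *algebraic natural proofs* [FSV18, GKSS17], which are efficiently computable equations for the set of polynomials with small circuits.

**Theorem 3.** *There is an absolute constant $c$ with the following property. Let $E$ be a nonzero polynomial function on $\mathbb C[y_1,\dots,y_k]_{\le k}$, of degree and circuit size at most $\sigma$. Suppose that $E$ vanishes at every $g$ with $\mathsf L(g)\le ck^3(s+n)$. Then every $f$ in $n$ variables, of degree at most $d$ and with $\underline{\mathsf L}(f)\le s$, satisfies*
$$\mathsf L(f)\le\sigma^{O(1)}(nd)^{O(k)}.$$

In particular, natural proofs of size $2^{k^{O(1)}}$ against circuits of size $2^{k^{\Omega(1)}}$ would give $\overline{\mathsf{VQP}}=\mathsf{VQP}$. Valiant's conjecture $\mathsf{VNP}\not\subseteq\mathsf{VQP}$ would then be equivalent to its border version. Conversely, separating $\mathsf{VQP}$ from its closure would rule out such natural proofs.

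For constant depth, suitable equations exist by the work of Limaye, Srinivasan and Tavenas [LST21].

**Theorem 4.** *Fix $\Delta$ and $\eta>0$. If $f$ is a limit of circuits of depth $\Delta$ with $s$ wires and unbounded fan-in, then $\mathsf L(f)\le2^{O(s^\eta)}$.*

We do not settle whether $\overline{\mathsf{VF}}\subseteq\mathsf{VNP}$, nor Forbes's conjecture, recalled in [DGIJL24], that Waring rank is polynomially bounded by border Waring rank and degree. For formulas of size at least $n^2$ in $n$ variables, Theorem 1 does not improve on listing the monomials.

### Proof ideas

We do not try to control the approximating sequence. We use it only to obtain polynomial identities, because identities survive the limit.

Suppose that each variable is read at most $p$ times, and fix all but $t$ variables to constants. The remaining formula is described by $O(pt)$ parameters. This is the observation behind the lower bounds of Nechiporuk [Nec66] and Kalorkoti [Kal85]. The restriction has $2^t$ multilinear coefficients, so for a suitable $t=O(\log p)$ they satisfy a nonzero equation. These coefficients are partial derivatives of $f$ at the chosen point. Thus $f$ satisfies a nonlinear partial differential equation for every set of $t$ variables, and each of these equations has circuit size $2^{\tilde O(p)}$.

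We then show that these equations locally determine the derivatives involving $t$ distinct variables from those involving fewer. This gives a closed differential system with $(nd)^{O(t)}$ unknown functions. Its initial values are complex numbers, which a circuit may use for free. Solving the system one degree at a time produces a circuit for $f$.

For a small example, let $f$ be a nonzero limit of products of affine univariate polynomials in distinct variables. Then $f\,\partial_i\partial_jf=\partial_if\,\partial_jf$ for $i\ne j$, and $\partial_i^2f=0$. Near a point where $f\neq0$, the derivatives of the $n+1$ functions $f,\partial_1f,\dots,\partial_nf$ are rational functions of these same functions. So their values at one point determine $f$.

Reconstructing a polynomial from an annihilator goes back to Kabanets and Impagliazzo [KI04]. The closest technique is that of Guo, Kumar, Saptharishi and Solomon [GKSS22], who recover a polynomial in few variables from an equation satisfied by its Taylor coefficients. Lemmas 8 and 9 adapt their argument. The new steps are to combine equations on many small sets of variables into one system of manageable size, and to apply this to limits.

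Two further lines of work are related. Lower bounds were turned into learning algorithms in [CIKK16, GKS20], and derivatives of equations were used to deborder strength in [BDLZ25].

## 2 Debordering formulas and determinants

This section proves Theorems 1 and 2.

### 2.1 Definitions

Circuits and formulas have fan-in two and may use arbitrary complex constants. The size of a circuit is its number of gates. A branching program is an acyclic graph with a source and a sink, in which each edge is labelled by a variable or a constant. It computes the sum, over all paths from source to sink, of the product of the labels. Limits are taken coefficientwise. In asymptotic bounds we assume that $n,d,s,\sigma\ge2$.

We use two standard facts.

- If the inputs of a circuit lie in the quotient of a polynomial ring by a monomial ideal, of dimension $M$, then each gate can be simulated on coefficient vectors with $O(M^2)$ gates. Similarly, tracking homogeneous components up to degree $d$ costs $O(d^2)$ gates per gate.
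- A polynomial of degree at most $d$ and circuit size $\sigma$ has formula size $(\sigma d)^{O(\log d)}$ [Hya79, VSBR83].

For $\gamma\in\mathbb N^n$ we write $\partial^\gamma=\prod_i\partial_i^{\gamma_i}$ and $|\gamma|=\sum_i\gamma_i$. We identify a set $U\subseteq[n]$ with its indicator vector. For $S\subseteq[n]$, put
$$J_Sf=(\partial^Uf)_{U\subseteq S}.$$
The vector $J_Sf(a)$ lists the multilinear coefficients of $y\mapsto f(a+y)$, where $y$ is supported on $S$.

**Definition 5.** A *local equation* for $f$ on $S$ is a nonzero polynomial $E$ in variables $(u_U)_{U\subseteq S}$ such that $E(J_Sf)=0$ identically. Its *cost* is the maximum of its degree and its circuit size.

If $E$ is a local equation for every member of a convergent sequence, then by continuity it is a local equation for the limit.

### 2.2 Restrictions and local equations

**Lemma 6.** *Let $\varphi:\mathbb C^P\to\mathbb C^N$ be a polynomial map of degree at most $D$, with $P,D\ge1$ and $N\ge2P$. Then some nonzero polynomial of degree and circuit size $(2D)^{O(P)}$ vanishes on the image of $\varphi$.*

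*Proof.* Let $M=10D$. The polynomials in the first $2P$ coordinates with all individual degrees below $M$ form a space of dimension $M^{2P}$. Composition with $\varphi$ maps this space linearly to polynomials of degree at most $2PMD$ in $P$ variables. The target space has dimension
$$\binom{P+2PMD}{P}\le\big(e(1+2MD)\big)^P\le(9MD)^P<M^{2P}.$$
So the kernel contains a nonzero polynomial. It has degree at most $2PM$, and we compute it as a sum of at most $M^{2P}$ monomials. ∎

**Lemma 7.** *In both cases of Theorem 2, there is $t=O(\log p)$ such that $f$ has a local equation on every set $S$ of $t$ variables. The cost is $2^{O(p\log^2p)}$ in the first case and $2^{O(p^2\log^3p)}$ in the second.*

*Proof.* Let $f=\lim_j f_j$, and fix a set $S$ of size $t$.

*Formulas.* In a formula for $f_j$, substitute $a_i+y_i$ for $x_i$ when $i\in S$, and $a_i$ otherwise. Replace every subformula that contains no $y_i$ by a constant. A gate with one constant input now acts as an affine map $z\mapsto\alpha z+\beta$, and consecutive affine maps can be merged.

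The result is either a constant or a binary tree with $\ell\le pt$ leaves. The leaves are labelled by variables $y_i$, the inner nodes by $+$ or $\times$, and each of the $2\ell-1$ nodes is followed by an affine map. The labelled tree does not depend on $a$. There are finitely many such trees, so after passing to a subsequence it does not depend on $j$ either.

The affine maps have at most $4pt$ coefficients, and each occurs once in the formula. Hence all vectors $J_Sf_j(a)$ lie in the image of a single polynomial map with $P=4pt$ parameters and degree at most $D=4pt$.

*Determinants.* Let $f_j=\det A(x)$, where $A(x)=A_0+\sum_ix_iA_i$. Factor $A_i=B_iC_i$, where $B_i$ has $p$ columns. For $i\in S$, place the $B_i$ side by side to form $B$, and stack the $C_i$ to form $C$. Let $Y$ be the block diagonal matrix with blocks $y_iI_p$. If $f_j(a)\ne0$, then
$$f_j(a+y)=\det\big(A(a)+BYC\big)=f_j(a)\det\big(I_{pt}+Y\,CA(a)^{-1}B\big).$$
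So $J_Sf_j(a)$ lies in the image of the map that sends $(\lambda,M)$ to the multilinear coefficients of $\lambda\det(I_{pt}+YM)$. This map has $P=(pt)^2+1$ parameters and degree at most $D=pt+1$.

The points with $f_j(a)\neq0$ are dense unless $f_j=0$, and the image contains $0$. Therefore any polynomial vanishing on the image vanishes at $J_Sf_j(a)$ for all $a$.

In either case, take the least $t\geq 1$ with $2^t\ge2P$. Then $t=O(\log p)$. Lemma 6 gives a common local equation for the $f_j$ of the stated cost, and it passes to the limit. ∎

### 2.3 From local equations to circuits

We first arrange that an equation can be solved for one of its variables.

**Lemma 8.** *Let $g_1,\dots,g_N$ be polynomials, and let $E\in\mathbb C[u_1,\dots,u_N]$ be nonzero, of degree and size at most $\sigma$, with $E(g)=0$. Then there are an index $j$ and a polynomial $E'\in\mathbb C[u_1,\dots,u_j]$ of size $O(\sigma^2)$ such that*
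$$E'(g)=0\qquad\text{and}\qquad\frac{\partial E'}{\partial u_j}(g)\ne0 .$$

*Proof.* Consider $E(g_1,\dots,g_{N-1},u_N)$ as a polynomial in $u_N$.

If it is zero, substitute for $u_N$ a constant that keeps $E$ nonzero, and repeat with $N-1$ variables. This cannot remove all the variables, since a nonzero constant does not vanish at $g$.

Otherwise $g_N$ is a root of this polynomial, of some multiplicity $e\ge1$. Take $j=N$ and $E'=\partial^{e-1}E/\partial u_N^{e-1}$. Up to a scalar, $E'$ is a coefficient of $E(u_1,\dots,u_N+\lambda)$ as a polynomial in $\lambda$. Interpolation computes it from $\sigma+1$ copies of the circuit for $E$. ∎

The next lemma solves a differential system that is given in implicit form.

**Lemma 9.** *Let $\theta=(\theta_1,\dots,\theta_P)$ be polynomials of degree at most $d$ in $x_1,\dots,x_n$. Let $G_l$ and $H_{l,i}$, for $l\le P$ and $i\le n$, be polynomials in $P$ variables, each of circuit size at most $\sigma$. Suppose that*
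$$\partial_i\big(G_l(\theta)\big)=H_{l,i}(\theta)\qquad\text{for all }l,i,$$
*and that the Jacobian matrix $J$ of $G=(G_1,\dots,G_P)$ at $\theta(a)$ is invertible for some $a\in\mathbb C^n$. Then every $\theta_l$ has circuit size $(\sigma Pnd)^{O(1)}$.*

*Proof.* After a translation we may take $a=0$. Write $[h]_e$ for the homogeneous component of degree $e$, and let $\theta_{<e}=\sum_{j<e}[\theta]_j$. Put $H_i=(H_{l,i})_l$.

For $e\ge1$, expanding $G$ around $\theta(0)$ gives
$$[G(\theta)]_e=J\,[\theta]_e+[G(\theta_{<e})]_e .$$
Euler's formula and the hypothesis give
$$e\,[G(\theta)]_e=\sum_ix_i\,[H_i(\theta_{<e})]_{e-1}.$$
Therefore
$$[\theta]_e=J^{-1}\Big(\frac1e\sum_ix_i\,[H_i(\theta_{<e})]_{e-1}-[G(\theta_{<e})]_e\Big).$$

Both $[\theta]_0$ and $J^{-1}$ are constants. Given gates for $[\theta]_0,\dots,[\theta]_{e-1}$, we compute $[\theta]_e$ with $O(\sigma Pnd^2+P^2)$ further gates. After $d$ steps we add up the components. ∎

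We can now prove the reconstruction theorem.

**Theorem 10.** *Let $f\in\mathbb C[x_1,\dots,x_n]$ have degree at most $d$, and let $t\ge1$. Suppose that $f$ has a local equation of cost at most $\sigma$ on every set of $t$ variables. Then*
$$\mathsf L(f)\le\sigma^{O(1)}(nd)^{O(t)}.$$

*Proof.* If $n<t$, then $f$ has at most $(d+1)^t$ monomials. So assume $n\ge t$.

Let $\prec$ be the graded lexicographic order on $\mathbb N^n$. For each set $S$ of size $t$, apply Lemma 8 to the local equation on $S$, with its variables ordered by $\prec$. We obtain a set $U_S\subseteq S$ and a polynomial $E_S$ of size $O(\sigma^2)$. It involves only the variables $u_V$ with $V\subseteq S$ and $V\preceq U_S$, and it satisfies
$$E_S(J_Sf)=0,\qquad c_S:=\frac{\partial E_S}{\partial u_{U_S}}(J_Sf)\ne0 .$$
Choose a point $a$ at which none of the finitely many polynomials $c_S$ vanishes.

Let
$$\mathcal B=\{\gamma\in\mathbb N^n:\ |\gamma|\le d,\ |\operatorname{supp}\gamma|\le t\},\qquad \theta=(\partial^\gamma f)_{\gamma\in\mathcal B}.$$
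Then $|\mathcal B|\le(nd+1)^t$. For each $\gamma\in\mathcal B$ we define a polynomial $G_\gamma$ in the variables $(u_\beta)_{\beta\in\mathcal B}$.

*Case $|\operatorname{supp}\gamma|<t$.* Set $G_\gamma=u_\gamma$. If $|\gamma|<d$, then $\gamma+e_i\in\mathcal B$ for every unit vector $e_i$, and we set $H_{\gamma,i}=u_{\gamma+e_i}$. If $|\gamma|=d$, we set $H_{\gamma,i}=0$. In both cases $\partial_i(G_\gamma(\theta))=H_{\gamma,i}(\theta)$.

*Case $|\operatorname{supp}\gamma|=t$.* Let $S=\operatorname{supp}\gamma$. Since $U_S\subseteq S$, the vector $\mu=\gamma-U_S$ has nonnegative entries. Define
$$G_\gamma=\mu!\cdot\operatorname{coeff}_{y^\mu}\,E_S\Big(\Big(\sum_{\nu\le\mu}u_{V+\nu}\,\frac{y^\nu}{\nu!}\Big)_{V\subseteq S,\ V\preceq U_S}\Big),$$
where $\nu\le\mu$ is meant coordinatewise.

Every index $V+\nu$ that occurs has support in $S$ and degree at most $|\gamma|$, so it lies in $\mathcal B$. By Taylor's formula,
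$$G_\gamma(\theta)=\partial^\mu\big(E_S(J_Sf)\big)=0,$$
so we may set $H_{\gamma,i}=0$. We can evaluate $E_S$ modulo the monomials $y_i^{\mu_i+1}$, in a ring of dimension at most $(d+1)^t$. Hence $G_\gamma$ has size $\sigma^{O(1)}d^{O(t)}$.

Moreover $V+\nu\preceq\gamma$, with equality only for $V=U_S$ and $\nu=\mu$. Thus $G_\gamma$ involves only variables $u_\beta$ with $\beta\preceq\gamma$, and the chain rule gives
$$\frac{\partial G_\gamma}{\partial u_\gamma}(\theta)=c_S .$$

The Jacobian matrix of $(G_\gamma)_{\gamma\in\mathcal B}$ at $\theta(a)$ is therefore triangular with respect to $\prec$. Its diagonal entries are $1$ or $c_S(a)$, so it is invertible. Since $f$ is one of the entries of $\theta$, Lemma 9 completes the proof. ∎

### 2.4 Subexponential debordering

*Proof of Theorem 2.* In both cases the approximating polynomials have degree at most $p$ in each variable, so $\deg f\le pn$. Apply Theorem 10 with the local equations of Lemma 7. The resulting factor $(pn^2)^{O(\log p)}$ is $2^{O(\log^2p)}n^{O(\log p)}$. ∎

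*Proof of Theorem 1.* Let $f$ be a limit of formulas, or of branching programs, of size at most $s$. After passing to a subsequence, each variable $x_i$ occurs a fixed number $p_i$ of times, and $\sum_ip_i\le s$. So $f$ involves at most $s$ variables and has degree at most $s$.

Fix a threshold $p\ge2$, and call $x_i$ *heavy* if $p_i>p$. There are $h\le s/p$ heavy variables. Write $f=f(x,z)$, where $z$ lists the heavy ones. Lagrange interpolation gives
$$f(x,z)=\sum_{b\in\{0,\dots,s\}^h}\lambda_b(z)\,f(x,b),\tag{1}$$
where each $\lambda_b$ is a product of univariate polynomials and has circuit size $s^{O(1)}$. The sum has $2^{O((s/p)\log s)}$ terms. Each $f(x,b)$ is a limit of formulas, or of branching programs, in which every variable occurs at most $p$ times.

*Formulas.* Take $p=\lceil\sqrt s\,\rceil$. Theorem 2(1) and (1) give
$$\mathsf L(f)\le2^{O(\sqrt s\log^2s)}.$$
Converting this circuit to a formula multiplies the exponent by $O(\log s)$.

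*Branching programs.* Let $N$ be the matrix of edge labels of a branching program. It is nilpotent, so $\det(I-N)=1$, and the program computes an entry of $(I-N)^{-1}$. By Cramer's rule this entry is a minor of $I-N$ up to sign, and the sign can be absorbed into a row.

If $x_i$ labels at most $p$ edges, then its coefficient matrix in this minor has rank at most $p$. So Theorem 2(2) applies to each $f(x,b)$. Taking $p=\lceil s^{1/3}\rceil$ in (1) gives
$$\mathsf L(f)\le2^{O(s^{2/3}\log^3s)}.$$
Convert this circuit to a formula. A formula can in turn be converted to a branching program with only a linear increase in size. ∎

## A Natural proofs and debordering

Local equations involve only multilinear coefficients, whereas a natural proof may involve all coefficients. We can allow this if the equation holds on all affine subspaces, rather than only on those parallel to coordinate subspaces.

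For $v=(v_1,\dots,v_k)\in(\mathbb C^n)^k$ and $\beta\in\mathbb N^k$, write $\partial_v^\beta=\prod_i\partial_{v_i}^{\beta_i}$, where $\partial_w$ is the derivative in direction $w$.

**Proposition 11.** *Let $f\in\mathbb C[x_1,\dots,x_n]$ have degree at most $d$. Let $E$ be a nonzero polynomial of degree and size at most $\sigma$ such that*
$$E\big((\partial_v^\beta f(a))_{|\beta|\le T}\big)=0\qquad\text{for all }a\text{ and }v.$$
*Then $\mathsf L(f)\le\sigma^{O(1)}(nd)^{O(k+T)}$.*

*Proof.* We may assume that $n>k$ and that $f$ is not constant.

*Choice of coordinates.* Apply Lemma 8 to the polynomials $\partial_v^\beta f(a)$ in $(a,v)$, ordered by increasing $|\beta|$. We get an equation $E'$ that involves only derivatives of order at most some $\tau\le T$, and that has a nonvanishing partial derivative in a variable of order $\tau$. Here $\tau\ge1$, since $f$ is not constant.

Let $c_\beta(a,v)$ be $\partial E'/\partial u_\beta$ evaluated at these derivatives. Then
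$$Q(a,v,z)=\sum_{|\beta|=\tau}c_\beta(a,v)\,z^\beta$$
is a nonzero polynomial. Fix $a$, $z\in\mathbb C^k$ and linearly independent $v_1,\dots,v_k$ with $Q(a,v,z)\ne0$. After a linear change of coordinates, which costs $O(n^2)$ gates, we have $v_i=e_i$.

For $w\in W=\operatorname{span}(e_{k+1},\dots,e_n)$, put
$$v(w)=(e_i+z_iw)_{i\le k},\qquad\pi(w)=Q(a,v(w),z).$$
The polynomial $\pi$ is nonzero, because $\pi(0)\ne0$.

*The system.* Write $|\gamma|_W=\sum_{i>k}\gamma_i$, and let
$$\mathcal B=\{\gamma:\ |\gamma|\le d,\ |\gamma|_W\le\tau\},\qquad\theta=(\partial^\gamma f)_{\gamma\in\mathcal B}.$$
Then $|\mathcal B|\le(d+1)^k(n+1)^T$. We use two kinds of polynomials in the variables $(u_\gamma)_{\gamma\in\mathcal B}$.

1. The variables $u_\gamma$ with $|\gamma|_W<\tau$. Each first derivative of $\theta_\gamma$ is either zero or an entry of $\theta$.
2. For $w\in W$, and $\mu$ supported on $[k]$ with $|\mu|\le d-\tau$, the polynomial $G_{w,\mu}$ that expresses
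$$\partial^\mu\Big(E'\big((\partial^\beta_{v(w)}f)_\beta\big)\Big)$$
in terms of the derivatives of $f$. It involves only indices in $\mathcal B$, and $G_{w,\mu}(\theta)=0$.

As in the proof of Theorem 10, each $G_{w,\mu}$ has size $\sigma^{O(1)}(nd)^{O(k+T)}$. It remains to show that the differentials of these polynomials at $\theta(a)$ have no common nonzero kernel vector. We can then select $|\mathcal B|$ of them with an invertible Jacobian and apply Lemma 9.

*The kernel.* Suppose that there is a nonzero kernel vector. Write it as $(\partial^\gamma g(0))_{\gamma\in\mathcal B}$, where $g$ is a polynomial supported on $\mathcal B$. The polynomials of the first kind force every monomial of $g$ to have $|\gamma|_W=\tau$.

Let $g_N$ be the lowest nonzero homogeneous component of $g$, so that $\tau\le N\le d$. For $\mu$ supported on $[k]$ with $|\mu|=N-\tau$, the differential of $G_{w,\mu}$ gives
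$$0=\partial^\mu\Big(\sum_{|\beta|\le\tau}c_\beta(a+x,v(w))\,\partial_{v(w)}^\beta g\Big)\Big|_{x=0}=\sum_{|\beta|=\tau}c_\beta(a,v(w))\,\partial^\mu\partial_{v(w)}^\beta g_N=\pi(w)\,\partial^\mu\partial_w^\tau g_N .$$
The second equality holds because the derivatives of $g$ of order below $N$ vanish at $0$. The third holds because a derivative of order $N$ with fewer than $\tau$ factors from $W$ annihilates $g_N$.

Since $\pi\neq0$, we get $\partial^\mu\partial_w^\tau g_N=0$ for all $w\in W$. The powers $\partial_w^\tau$ span all homogeneous operators of order $\tau$ in the directions of $W$. So every coefficient of $g_N$ is zero, a contradiction. ∎

*Proof of Theorem 3.* Let $f=\lim_jf_j$ with $\mathsf L(f_j)\le s$. The truncation of $f_j(a+\sum_{i\le k}y_iv_i)$ to degree at most $k$ has circuit size $O(k^2(s+nk))$. This is at most $ck^3(s+n)$ for a suitable constant $c$. So $E$ vanishes at this truncation, and by continuity it also vanishes at the corresponding truncation of $f$.

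The coefficients of the latter are $\partial_v^\beta f(a)/\beta!$. Rescale the variables of $E$ and apply Proposition 11 with $T=k$. ∎

**Corollary 12.** *Suppose that there are nonzero polynomial functions $E_k$ on $\mathbb C[y_1,\dots,y_k]_{\le k}$, of degree and size $2^{k^{O(1)}}$.*

1. *If, for every constant $b$ and all large $k$, $E_k$ vanishes on the polynomials of circuit size at most $k^b$, then every family in $\overline{\mathsf{VP}}$ has circuits of size $2^{n^{o(1)}}$.*
2. *If, for some $\eta>0$ and all large $k$, $E_k$ vanishes on the polynomials of circuit size at most $2^{k^\eta}$, then $\overline{\mathsf{VQP}}=\mathsf{VQP}$.*

*Proof.* Apply Theorem 3. For the first claim take $k=\lceil n^\epsilon\rceil$, with $\epsilon>0$ arbitrarily small. For the second take $k=\lceil(C\log(sn))^{1/\eta}\rceil$, with $C$ a large constant. ∎

## B Debordering constant-depth circuits

The local equations for Theorem 4 come from the relative rank method of [LST21]. We need only a qualitative form of their bound, and we include a proof.

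*Proof of Theorem 4.* After passing to a subsequence, we may assume that $f$ has at most $s+1$ variables. Its degree is at most $s^\Delta$. We may also assume that $s$ is large. Put
$$M=\lceil s^{\eta/2}\rceil,\qquad C=\lceil2\Delta/\eta\rceil+2,$$
so that $s^\Delta M^{-C}\le M^{-2}$. Define $t_0=2$ and $t_{j+1}=4Ct_j^2$, and let $T=t_{2\Delta}$. Implicit constants below depend only on $\Delta$ and $\eta$.

*Relative rank.* Choose $w_1,\dots,w_T\in\{\sqrt2,-1\}$ greedily, so that $|\sum_iw_i|\le\sqrt2$. For a nonempty $I\subseteq[T]$, the sum $w_I=\sum_{i\in I}w_i$ has the form $b\sqrt2-b'$ with $b+b'=|I|$. Hence
$$|w_I|=\frac{|2b^2-b'^2|}{b\sqrt2+b'}\ge\frac1{2|I|}.$$

Let $k=\sum_i\lceil M^{|w_i|}\rceil=O(s^{\eta/\sqrt2})$. Partition a given set $S$ of $k$ variables into sets $Y_i$ of sizes $\lceil M^{|w_i|}\rceil$.

For a polynomial $h$ in these variables, let $h_I$ be the part whose monomials contain exactly one variable from each $Y_i$ with $i\in I$, and no other variables. Arrange its coefficients in a matrix. The sets with $w_i>0$ index the rows, and the other sets index the columns. Define
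$$\rho_I(h)=\frac{\text{rank}}{\sqrt{\#\text{rows}\cdot\#\text{columns}}}.$$

This quantity is subadditive, and it does not change when $h$ is multiplied by a nonzero scalar. It is multiplicative on products $h_Ih'_{I'}$ with $I\cap I'=\emptyset$, since the matrix of such a product is a Kronecker product. We always have $\rho_I\le1$. For $I\ne\emptyset$, comparing the numbers of rows and columns gives
$$\rho_I(h)\le2^{|I|}M^{-|w_I|/2}\le2^{|I|}M^{-1/(4|I|)}.\tag{2}$$

Call $h$ *$(B,t)$-good*, for $B\ge1$, if $\rho_I(h)\le BM^{-C}$ whenever $|I|\ge t$. This property depends only on the terms of degree at most $T$. Affine polynomials are $(1,t_0)$-good. A linear combination of at most $s$ polynomials that are $(B,t)$-good is $(sB,t)$-good.

*Short products.* We claim that a product of at most $2T$ polynomials that are $(B,t)$-good is $(O(B),4Ct^2)$-good.

Let $|I|\ge4Ct^2$. The $I$-part of the product is a sum of $O(1)$ terms, one for each way of distributing $I$ among the factors. If some factor receives at least $t$ indices, the term has relative rank at most $BM^{-C}$. Otherwise at least $4Ct$ factors receive a nonempty set of size below $t$. By (2), the term then has relative rank at most $2^TM^{-C}$. This proves the claim.

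*Long products.* Consider a product of at most $s$ polynomials that are $(B,t_j)$-good. If more than $T$ factors have constant term zero, the product has no terms of degree at most $T$. Otherwise it equals, up to a scalar,
$$g_1\cdots g_l\cdot\exp\Big(\sum_i\log(1+h_i)\Big),\qquad l\le T.$$
Here the $g_i$ are the factors with constant term zero, and the $1+h_i$ are the other factors, rescaled to have constant term one.

We may truncate $\log$ and $\exp$ at degree $T$. By the claim on short products, the sum inside $\exp$ is $(O(sB),t_{j+1})$-good. Applying the claim again, the whole product is $(O(sB),t_{j+2})$-good.

*The equation.* Let $f_j$ be one of the approximating polynomials, and let $h(y)=f_j(a+y)$ with $y$ supported on $S$. By induction on the depth, $h$ is $(O(s^\Delta),T)$-good. Therefore
$$\rho_{[T]}(h)=O(M^{-2}).$$
A matrix of full rank would give $\rho_{[T]}(h)\ge2^{-T}M^{-1}$, since $|w_{[T]}|\le\sqrt2$. So for large $s$, every maximal minor of the matrix of $h_{[T]}$ vanishes.

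The entries of this matrix are distinct coordinates of $J_Sf_j(a)$. Any one maximal minor is thus a local equation on $S$ for every $f_j$, and hence for $f$. Its cost is $k^{O(T)}$. Theorem 10 now gives
$$\mathsf L(f)\le2^{O(k\log s)}\le2^{O(s^\eta)}.\qquad∎$$
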